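# An asymptotic formula for the multiplication table problem in $\mathbb F_q[t]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, as $b\to\infty$, for the proportion of monic polynomials of degree $n$ over $\mathbb F_q$ with a divisor of degree $b$. It is uniform in $q$ and in $n\ge 2b$. The case $n=2b$ gives the asymptotic size of the function field multiplication table. The formula also shows that a divisor of exactly the middle degree is less likely than one of a nearby degree, by a factor tending to $\log 2$.

## 1. Introduction

Let $p_q(n,b)$ be the proportion of monic polynomials of degree $n$ over $\mathbb F_q$ with a divisor of degree $b$. Let $p_\infty(n,b)$ be the proportion of permutations of $n$ letters with an invariant set of size $b$. By symmetry we assume $n\ge 2b$. Let $\gamma$ be Euler's constant, and put
$$\theta=\frac1{\log 2},\qquad \delta=1-\theta+\theta\log\theta=0.08607\ldots,\qquad g(t)=\sum_{z\in t+\mathbb Z}\theta^{z}\bigl(1-e^{-2^{-z}}\bigr).$$
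The function $g$ is smooth and positive on $\mathbb R/\mathbb Z$.

### Previous results

Ford [4] found the order of magnitude in Erdős's multiplication table problem for integers. Adapting his method, Eberhard, Ford and Green [3] (for $q=\infty$) and Meisner [8] (for finite $q$) proved
$$p_q(n,b)\asymp b^{-\delta}(1+\log b)^{-3/2}\qquad(1\le b\le n/2).\tag{1}$$
Versions for arithmetic progressions appear in [1]. To my knowledge, (1) is the best previous estimate for polynomials over a fixed field.

Green and Sawhney [6] recently obtained an asymptotic for permutations in the limit $n\to\infty$:
$$\lim_{n\to\infty}p_\infty(n,b)\sim f(\log_2b)\,b^{-\delta}(\log b)^{-3/2}.\tag{2}$$
Here $f$ is a convolution of $g$ with two positive measures. They showed that $\max g/\min g<1+2\cdot10^{-7}$, and announced an asymptotic for the integer multiplication table.

### New results

Let $q$ range over the prime powers and $\infty$, let $h\in\{0,1,\dots,\infty\}$, and let $u\in[2,\infty]$. Let $\mathcal K$ be the compact space of triples $(q,h,u)$ with $h=\infty$ or $u=2$. Formula (13) below defines positive measures $\mu_{q,h}$ and $\nu_u$ on $\mathbb R/\mathbb Z$. Put
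$$f_{q,h,u}=\frac{e^{\theta\gamma}(\log2)^{3/2}}{\sqrt{2\pi}}\;g*\mu_{q,h}*\nu_u .$$

**Theorem 1.** *The measures $\mu_{q,h}$ and $\nu_u$ are finite and nonzero, and $f_{q,h,u}(t)$ is positive and continuous on $\mathcal K\times\mathbb R/\mathbb Z$. As $b\to\infty$, uniformly in $q$ and in $n\ge2b$,*
$$p_q(n,b)=\frac{f_{q,h,u}(\log_2b)+o(1)}{b^{\delta}(\log b)^{3/2}},\qquad (h,u)=\begin{cases}(n-2b,\,2)&\text{if }n-2b\le\sqrt b,\\ (\infty,\,n/b)&\text{otherwise.}\end{cases}$$

**Corollary 2.** *Put $f_q=f_{q,0,2}$. The number of distinct products of two monic polynomials of degree $b$ over $\mathbb F_q$ is*
$$\bigl(f_q(\log_2 b)+o(1)\bigr)\frac{q^{2b}}{b^{\delta}(\log b)^{3/2}},$$
*uniformly in $q$. The function $f_q$ is smooth, and $\max f_q/\min f_q<1+2\cdot10^{-7}$. We have $f_q\to f_\infty$ as $q\to\infty$, but $f_q>f_\infty$ everywhere for each finite $q$.*

**Corollary 3.** *If $k\to\infty$ and $k=o(b)$, then, uniformly in $q$,*
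$$\frac{p_q(2b,b)}{p_q(2b,b-k)}\longrightarrow\log2 .$$

Formula (2) is the case $q=h=u=\infty$ of Theorem 1. The main new content is the asymptotic for every finite field, throughout the range $n\geq 2b$. Permutations with finite $n$ are covered as a by-product. They are also studied, under Ewens measures, in the recent preprint [11], with which I have not compared that special case. I obtain no rate for the $o(1)$ and, as in [6], do not decide whether the periodic functions are nonconstant.

### Method and credit

The barrier condition of Section 3 comes from Ford [4]. The picture in which the smallest and largest parts contribute independent factors to a Poisson parameter is due to Green and Sawhney [6]. Our proof does not use (2). We obtain the Poisson law by computing all moments. That computation is related to the moment method for number partitioning [2] and to the counting of subspaces spanned by $0$–$1$ vectors in [5].

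We use the lower bound in (1) for $q=\infty$, the bound on $\max g/\min g$ (only in Corollary 2), and three classical facts.

* **Mecke's formula** [7, Theorem 4.1]. For a Poisson process $\Pi$ of intensity $\Lambda$ and $F\ge0$, we have $\mathbb E\sum_{p\in\Pi}F(p,\Pi)=\int\mathbb EF(p,\Pi\cup\{p\})\,d\Lambda(p)$.
* **The ballot theorem** [9]. If $N_t$ is a rate one Poisson counting process, then $\mathbb P(N_s\le s\text{ for all }s\le t\mid N_t=k)=1-k/t$ for $0\le k\le t$.
* **Buchstab's function** [10, III.6]. The function defined for $v\ge1$ by $v\omega(v)=1+\int_1^{\max(1,v-1)}\omega$ takes values in $[0,1]$, has bounded variation on $[1,\infty)$, and tends to $e^{-\gamma}$.

Implied constants never depend on $q$.

## 2. Reduction to a Poisson process

Let $\pi_q(k)$ count the monic irreducibles of degree $k$. A *random block of length $d$* is the set $D_d=\{0,k,2k,\dots,d\}$, where $k\mid d$ is chosen with probability $k\pi_q(k)/q^d$. For $q=\infty$ take $k=d$. The block is *split* if $k<d$. Since $k\pi_q(k)\le q^k$,
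$$\mathbb P(D_d\text{ is split})\le 2^{1-d/2}.\tag{3}$$

The generating function of factorization types is
$$\prod_k\Bigl(1-\frac{y_kz^k}{q^k}\Bigr)^{-\pi_q(k)}=\exp\Bigl(\sum_d\frac{z^d}{d}\sum_{k\mid d}\frac{k\pi_q(k)}{q^d}y_k^{d/k}\Bigr).$$
Compare this with the cycle index of the symmetric groups. It shows that the set of degrees of divisors of a random monic polynomial of degree $n$ is distributed as a sumset of independent blocks, whose lengths are the cycle lengths of a random permutation of $n$ letters. In particular,
$$p_q(n,b)\ge p_\infty(n,b).\tag{4}$$

Put $\ell_d=\sum_{j\le d}1/j$. Define $d(t)=d$ for $\theta\ell_{d-1}<t\le\theta\ell_d$, so that $d(t)\asymp2^t$. Set
$$V=\theta\ell_b=\log_2b+\theta\gamma+O(1/b).$$
Under $\mathbb P$, let $\Pi$ be a rate one Poisson process on $(0,\infty)$ in which each point $t$ carries an independent block of length $d(t)$. Write
$$N_t=|\Pi\cap(0,t]|,\qquad X_t=t-N_t.$$
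Let $B_t$ be the sumset of the blocks at the points of $(0,t]$, the empty sumset being $\{0\}$. Put $S=\max B_V$, and let $\mathcal H$ be the event that $B_V$ contains $b$ or $n-b$. Finally, let $w_\infty=e^{-\gamma}$, and for finite $u$ put
$$w_u(s)=\begin{cases}\omega(u-s)&s<u-1,\\ 1/u&u-1\le s<u,\\ 0&s\ge u.\end{cases}$$

**Lemma 4.** *Uniformly for $n\geq 2b$,*
$$p_q(n,b)=e^\gamma2^{-\delta V}\,\mathbb E\bigl[\theta^{X_V}w_{n/b}(S/b)1_{\mathcal H}\bigr]+O(1/b).$$

*Proof.* Let $\mathbb P_0$ be the law of the process on $(0,V]$ when the rate is $1/\theta$. Its density with respect to $\mathbb P$ is
$$\theta^{-N_V}e^{(1-1/\theta)V}=2^{-\delta V}\theta^{X_V}.$$
Under $\mathbb P_0$, the numbers of blocks of lengths $d\le b$ are independent Poisson variables with means $1/d$.

Let $r(m)$ be the proportion of permutations of $m$ letters with no cycle of length at most $b$. Set $r(0)=1$, and $r(m)=0$ for $m<0$. By Cauchy's formula for cycle types, the blocks of length at most $b$ in the permutation model have density $e^{\ell_b}r(n-S)$ with respect to their law under $\mathbb P_0$. By (3), some longer block splits with probability $O(1/b)$. Hence
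$$p_q(n,b)=e^{\ell_b}\,\mathbb E_0\bigl[r(n-S)1_{b\in B_V}\bigr]+O(1/b).\tag{5}$$
Only $S<n-b$ and $S=n$ contribute.

For $m>b$ we have $mr(m)=1+\sum_{b<j<m-b}r(j)$. Since $\omega$ has bounded variation, the difference $E(m)=br(m)-\omega(m/b)$ satisfies
$$m|E(m)|\le C+\sum_{b<j<m-b}|E(j)|$$
for an absolute constant $C$. Induction gives $|E(m)|\le C/b$. Therefore $e^{\ell_b}r(m)=e^\gamma\omega(m/b)+O(1/b)$. When $S<n-b$, the events $\{b\in B_V\}$ and $\mathcal H$ coincide. This gives the first branch of $w_u$.

For $S=n$, write $n$ as the sum of the block lengths and apply Mecke's formula:
$$\mathbb P_0(S=n,\ b\in B_V)=\frac1n\sum_{d\le b}\mathbb P_0(S=n-d,\ b\in B_V+D_d),$$
where $D_d$ is independent of the process. Cauchy's formula gives $\mathbb P_0(S=m)\le e^{-\ell_b}$ for all $m$. So, by (3), replacing $D_d$ by $\{0,d\}$ changes (5) by $O(1/n)$.

Since $B_V=S-B_V$, on $S=n-d$ we have $b-d\in B_V$ if and only if $n-b\in B_V$. Thus $S=n$ contributes
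$$\frac{e^\gamma b}{n}\,\mathbb P_0(n-b\le S<n,\ \mathcal H)+O(1/b)$$
to (5). This gives the second branch. ∎

## 3. Ballot estimates and truncation

For $x,y,t\ge0$ put
$$K_t(x,y)=\mathbb P\bigl(x+X_s\ge0\text{ for all }s\le t,\ \ x+X_t=y\bigr).$$

**Lemma 5.** *We have*
$$K_t(x,y)\ll(1+x)^2(1+y)(1+t)^{-3/2}.\tag{6}$$
*There is a continuous nondecreasing function $U\ge1$ such that, as $t\to\infty$,*
$$\sqrt{2\pi}\,t^{3/2}K_t(x,y)=U(x)y+o(1),\tag{7}$$
*uniformly for bounded $x,y$ with $x+t-y\in\mathbb Z$. Moreover $U(x)=\sum_yK_t(x,y)U(y)$ for every $t$.*

*Proof.* The ballot theorem gives $K_t(0,y)=(y/t)\mathbb P(N_t=t-y)$. Stirling's formula now gives (6) and (7) for $x=0$, with $U(0)=1$. It also gives $K_T(0,x)\gg(1+x)^{-2}$ for $T=x+\lfloor x^2\rfloor$. So (6) follows from $K_T(0,x)K_t(x,y)\le K_{T+t}(0,y)$.

The Markov property gives
$$K_{x+t}(0,y)=e^{-x}K_t(x,y)+\sum_{1\le k\le x}\frac{(x-k)x^{k-1}e^{-x}}{k!}K_t(x-k,y).$$
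Induction on $\lfloor x\rfloor$ proves (7), with
$$U(x)=e^x-\sum_{1\le k\le x}\frac{(x-k)x^{k-1}}{k!}U(x-k).$$
This function is continuous because the $k$th term vanishes at $x=k$.

For $a\ge0$ we have $K_t(x+a,y+a)\ge K_t(x,y)$, so $U(x+a)(y+a)\ge U(x)y$. Letting $y\to\infty$ proves monotonicity. For the last assertion, let $s\to\infty$ with $x+t+s\in\mathbb Z$ in the finite sum $K_{t+s}(x,1)=\sum_yK_t(x,y)K_s(y,1)$. ∎

From now on put $m=\min_{[0,V]}X\le0$ and $\Delta=X_V-2m$. Note that $\Delta\ge\max(-m,|X_V|)$.

**Lemma 6.** *Uniformly for $A\ge0$ and $n\geq 2b$,*
$$\mathbb E\bigl[\theta^{X_V}1_{\mathcal H}1_{\Delta\ge A}\bigr]\ll(3/4)^AV^{-3/2}.$$

*Proof.* Let $k\in\{b,n-b\}$. If $k\in B_V$, then $k$ is a sum of elements $c$, one from each block, and each $k-c$ lies in the sumset of the other blocks. Inserting a point lowers $X_V$ by $1$ and changes $\Delta$ by at most $1$. Hence Mecke's formula gives
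$$k\,\mathbb E\bigl[\theta^{X_V}1_{k\in B_V}1_{\Delta\ge A}\bigr]\le\sum_{c\ge1}\sum_{d\ge c}\frac cd\,\mathbb P(c\in D_d)\;\mathbb E\bigl[\theta^{X_V}1_{k-c\in B_V}1_{\Delta\ge A-1}\bigr].$$
The sum over $d$ is $O(1)$ by (3). So the quantity to be estimated is
$$\ll b^{-1}\,\mathbb E\bigl[\theta^{X_V}|B_V|\,1_{\Delta\ge A-1}\bigr].\tag{8}$$

Let $\tau$ be the first time at which $X_\tau=m$, and put $W=1+\sum_{t\in\Pi,\,t\le\tau}2^{t-\tau}$. Then $|B_\tau|\le1+\max B_\tau\ll2^\tau W$.

By minimality, the $j$th point of $(\tau,V]$ is at least $\tau+j$, so its block has length $\gg 2^j$. Also $\mathbb E|D_d|=2(1+O(1/d))$ by (3). Thus, given the positions of the points, the expectation of $|B_V|$ is
$$\ll W2^{\tau+N_V-N_\tau}\asymp bW2^{m-X_V}.$$
Put $\beta=\theta/2$, so that $1/\theta<\beta<3/4$. Then $\theta^{X_V}2^{m-X_V}=\theta^m\beta^{X_V-m}\le\beta^\Delta$. Hence (8) is $\ll\mathbb E[W\beta^\Delta1_{\Delta\ge A-1}]$, and it suffices to prove
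$$\mathbb E[W1_{\Delta\le a}]\ll a^{O(1)}V^{-3/2}\qquad(a\ge1).$$

The term $1$ in $W$ is handled by (6). For the rest, let $s$ range over $(V+\mathbb Z)\cap[0,V]$. The first such $s\ge\tau$ has $X_s\le1$, so
$$W-1\le2\sum_s1_{X_s\le1}\sum_{t\in\Pi,\,t\le s}2^{t-s}.$$
Mecke's formula, the Markov property and (6) give
$$\begin{aligned}\mathbb E[(W-1)1_{\Delta\le a}]&\ll\sum_s\mathbb P(m\ge-a,\ X_s\le2,\ X_V\le a+1)\\&\ll a^{O(1)}\sum_s(1+s)^{-3/2}(1+V-s)^{-3/2}\ll a^{O(1)}V^{-3/2}.\qquad∎\end{aligned}$$

## 4. A Poisson limit theorem for subset sums

Call a nondecreasing sequence $(j_i)_{i\ge1}$ of nonnegative integers *admissible* if
$$\sum_i\bigl(2^{j_i-i}+2^{-j_i}\bigr)<\infty.$$
Fix such a sequence. Let $\zeta_i$ be independent and uniform on $(0,1)$, and put $a_i=2^{-j_i-\zeta_i}$. The density of $a_i$ is $P_i(v)=\theta/v$ on $(2^{-j_i-1},2^{-j_i})$ and zero elsewhere. It is at most $3\cdot2^{j_i}$.

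With independent uniform $\varepsilon_i\in\{0,1\}$, define the following function of $a=(a_i)$:
$$\phi_\eta(v)=\frac1{2\eta}\,\mathbb P_\varepsilon\Bigl(\Bigl|\sum_i\varepsilon_ia_i-v\Bigr|<\eta\Bigr).$$
Write $[v]$ for the unit point mass at $v$.

**Proposition 7.** *(a) For each real $v$, as $\eta\to0$, $\phi_\eta(v)$ converges in every $L^r$, $r<\infty$, to a random variable $\phi(v)$. We set $\phi(\infty)=0$.*

*(b) Along a sequence $b\to\infty$, let $0\le j^b_1\le\dots\le j^b_M\le V-1$ be integers. Suppose that $M\to\infty$, that $j_i^b\to j_i$ for each $i$, and that*
$$\lim_{I\to\infty}\limsup_{b}\sum_{I<i\le M}\bigl(2^{j_i^b-i}+2^{-j_i^b}\bigr)=0.\tag{9}$$
*Let $T=T_b$ be finite sets of positive integers such that $\kappa_b=(2^M/b)\sum_{k\in T}[k/b]$ converges weakly on $[0,\infty]$ to a finite measure $\kappa$ of finite support. Put*
$$d_i=d(V-j_i^b-\zeta_i),\qquad R=\#\Bigl\{\varepsilon\in\{0,1\}^M:\sum_i\varepsilon_id_i\in T\Bigr\}.$$
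*Then $(\sum d_i/b,\,R)$ converges in law to $(\sum a_i,\,R_\infty)$, where, given $a$, the variable $R_\infty$ is Poisson with mean $\lambda=\int\phi\,d\kappa$.*

*Proof.* Fix $r\ge1$ and a continuous function $G$ on $[0,1]^{\mathbb N}$. Constants may depend on $r$, $G$ and the given sequences.

*Step 1: counting matrices.* Consider a matrix with columns $c_1,c_2,\ldots\in\{0,1\}^r$. Call $i$ a *pivot* if $c_i$ is outside the real span of the earlier columns. A $k$-dimensional subspace projects injectively onto some $k$ coordinates, so it contains at most $2^k$ points of $\{0,1\}^r$. Hence the number of $r\times M$ matrices with pivots $i_1<\dots<i_k$ is
$$\ll\prod_{l\le k}2^{M-i_l}.\tag{10}$$

If the subspace contains exactly $2^k$ such points, then every other coordinate is a linear form taking only the values $0,1$ on $\{0,1\}^k$. Such a form is zero or a single coordinate. Therefore:

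$(*)$ The column space of a rank $k$ matrix with distinct nonzero rows, where $k<r$, contains at most $2^k-1$ points of $\{0,1\}^r$.

*Step 2: proof of (a).* Let $c=(c_i)_{i\geq 1}$ have independent uniform columns. For $l\le r$, let $k_l$ be the first index at which the $l$th unit vector occurs. Given $c$, the signed measure $\mathbb E_a[G(a)1(\sum a_ic_i\in\cdot)]$ on $\mathbb R^r$ has density
$$\psi_c(\mathbf v)=\mathbb E_a\Bigl[G(a^*)\prod_{l\le r}P_{k_l}(a^*_{k_l})\Bigr].\tag{11}$$
Here $a^*$ is obtained from $a$ by replacing each $a_{k_l}$ by $v_l-\sum_{i\ne k_l}c_{il}a_i$, and the integrand is zero when the product vanishes. These sums involve none of $a_{k_1},\dots,a_{k_r}$, and for almost every $c$ they have no atoms. So $\psi_c$ is continuous, by bounded convergence.

Now condition instead on all $a_i$ except those at the pivots $i_1,\dots,i_r$. The pivot columns have a nonzero integer determinant, so $|\psi_c|\ll\prod_l2^{j_{i_l}}$. By (10), these pivots occur with probability $\ll\prod_l2^{-i_l}$. Admissibility gives $\mathbb E_c\sup|\psi_c|<\infty$. Hence $\psi=\mathbb E_c\psi_c$ is bounded and continuous. It has compact support, since $\sum a_i\le\sum2^{-j_i}$.

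The expectation $\mathbb E[G(a)\prod_l\phi_{\eta_l}(v_l)]$ is the average of $\psi$ over the box $\prod_l(v_l-\eta_l,v_l+\eta_l)$. Taking $G=1$ and $r=2$ shows that $\phi_\eta(v)$ is Cauchy in $L^2$. Taking $G=1$ and general $r$ shows that it is bounded in every $L^r$. This proves (a), and gives
$$\psi(\mathbf v)=\mathbb E\Bigl[G(a)\prod_l\phi(v_l)\Bigr].\tag{12}$$

*Step 3: negligible matrices.* The falling factorial $(R)_r$ counts the $r\times M$ matrices with distinct rows and $\sum d_ic_i\in T^r$. Their rows are nonzero, since $0\notin T$.

We have $\max_d\mathbb P(d_i=d)\ll2^{j_i^b}/b$ and $|T|\ll b2^{-M}$. For a matrix with pivots $i_1,\dots,i_k$, choose $k$ rows on which the pivot columns are independent. Given the other $d_i$, the sums in these rows determine $d_{i_1},\dots,d_{i_k}$. Therefore
$$\mathbb P\Bigl(\sum_i d_ic_i\in T^r\Bigr)\ll\prod_{l\le k}2^{j^b_{i_l}-M}.$$
By (10), all matrices with these pivots together contribute $\ll\prod_l2^{j^b_{i_l}-i_l}$ to $\mathbb E(R)_r$. In particular, by (9), every moment of $R$ is bounded.

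Call a matrix *$J$-good* if all $r$ unit vectors occur among its first $J$ columns. Its rows are then distinct. For a fixed $I$, the remaining matrices with distinct nonzero rows fall into three classes.

* Those with a pivot beyond $I$ contribute $\ll\sum_{I<i\le M}2^{j_i^b-i}$.
* Those with all pivots at most $I$ and rank $k<r$ contribute $\ll_I(1-2^{-k})^M$. This follows from $(*)$, as there are $O(1)$ possible column spaces.
* Those with all pivots at most $I$ and rank $r$ number at most $r(1-2^{-r})^J2^{rM}$, because they are not $J$-good. They contribute $\ll_I(1-2^{-r})^J$.

Let $b\to\infty$, then $J\to\infty$, then $I\to\infty$. The total contribution of the matrices that are not $J$-good tends to zero.

*Step 4: the main term.* Put $a^b=(d_1/b,\dots,d_M/b,0,\dots)$. By (9), $a^b\to a$ in $\ell^1$. The $J$-good matrices contribute $\int\psi_J^b\,d\kappa_b^{\otimes r}$ to $\mathbb E[G(a^b)(R)_r]$, where
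$$\psi_J^b(\mathbf v)=b^r\,\mathbb E\Bigl[G(a^b)\,1(c\text{ is $J$-good})\,1\Bigl(\sum_i a_i^bc_i=\mathbf v\Bigr)\Bigr]\qquad(\mathbf v\in b^{-1}\mathbb Z^r).$$

For each good $c$, solve for $d_{k_1},\dots,d_{k_r}$. This gives (11) with $a$ replaced by $a^b$, and $P_i(v)$ replaced by $P_i^b(v)=b\,\mathbb P(d_i=bv)$. For $i\le J$, the functions $P_i^b$ are uniformly bounded. By the definition of $d(t)$, we have $P_i^b(v_b)\to P_i(v)$ whenever $v_b\in b^{-1}\mathbb Z$ tends to a continuity point $v$ of $P_i$. Bounded convergence therefore gives
$$\psi_J^b(\mathbf v_b)\to\psi_J(\mathbf v):=\mathbb E_c\bigl[1(c\text{ is $J$-good})\,\psi_c(\mathbf v)\bigr]\quad\text{whenever }\mathbf v_b\to\mathbf v.$$
All these functions vanish outside a fixed compact subset of $\mathbb R^r$. Hence $\int\psi_J^b\,d\kappa_b^{\otimes r}\to\int\psi_J\,d\kappa^{\otimes r}$. Letting $J\to\infty$, and using Step 3 and (12), we obtain
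$$\mathbb E[G(a^b)(R)_r]\to\mathbb E[G(a)\lambda^r].$$

The pairs $(a^b,R)$ are tight, and all powers of $R$ are uniformly integrable. So every subsequential limit $(a,R_\infty)$ satisfies $\mathbb E[(R_\infty)_r\mid a]=\lambda^r$ almost surely, for all $r$. A Poisson law is determined by its moments, so this identifies the limit. Finally, (9) allows us to pass from finitely many coordinates of $a^b$ to their full sum. ∎

## 5. The two ends of the process

We define two families of finite measures on configurations in $(0,\infty)$, through their densities with respect to $\mathbb P$.

* For $x>0$, the measure $\mathbb Q_x$ has density $U(x+X_t)\,1(\min_{[0,t]}X\ge-x)$ on events determined up to time $t$. These densities are consistent by Lemma 5. The total mass is $U(x)$. The points carry blocks as before, so $\mathbb Q_x$ depends on $q$.
* For an integer $y\ge1$, the measure $\mathbb Q'_y$ has density $(y-X_j)\,1(y-X_i\ge1\text{ for }i=0,1,\dots,j)$ up to each integer time $j$. This is the martingale $y+N_j-j$ stopped at zero, so the densities are consistent. The total mass is $y$. Here we discard the blocks.

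The families increase with $x$ and $y$. Denote their increasing limits by $\mathbb Q$ and $\mathbb Q'$. Both are countable sums of finite measures, so Tonelli's theorem applies to them.

For the rest of this section, let $b\to\infty$ along a sequence, with field sizes $q_b\to q$. Let $x_b\to x>0$ with $x_b+V\in\mathbb Z$, and fix an integer $y\ge1$. Constants may depend on $x$ and $y$. Put
$$\mathcal E_y=\{m\ge-x_b,\ x_b+X_V=y\}.$$
By (7), $\mathbb P(\mathcal E_y)\sim U(x)y/(\sqrt{2\pi}\,V^{3/2})$.

For integers $0\le j<V$, *cell $j$* is $(V-j-1,V-j]\cap(0,V]$. List the cell indices of the points of $\Pi\cap(0,V]$ as $j_1^b\le j_2^b\le\cdots$.

**Lemma 8.** *(a) Up to a null set, $\mathcal E_y$ is determined by the numbers of points in the cells.*

*(b) Fix an integer $L$. Given $\mathcal E_y$, the joint law of $\Pi\cap(0,L]$, with its blocks, and $(V-\Pi)\cap[0,L)$ converges in total variation to the corresponding marginal of $\mathbb Q_x\otimes\mathbb Q'_y/(U(x)y)$.*

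*(c) For $0\le j<V$,*
$$\mathbb E\Bigl[\sum_{i:\,j_i^b=j}\bigl(2^{j-i}+2^{-j}\bigr)\Bigm|\mathcal E_y\Bigr]\ll\bigl(1+\min(j,V-j)\bigr)^{-3/2}.$$

*Proof.* (a) At the right endpoint $t$ of a cell, $x_b+X_t$ is an integer. Almost surely, $x_b+X\geq 0$ throughout that cell if and only if $x_b+X_t\ge1$.

(b) Put $N_i'=N_V-N_{V-i}$. The conditional law has the following density with respect to the unconditional law:
$$1\Bigl(\min_{[0,L]}X\ge-x_b\Bigr)\,1\bigl(y+N_i'-i\ge1\text{ for }i\le L\bigr)\,\frac{K_{V-2L}(x_b+X_L,\ y+N_L'-L)}{K_V(x_b,y)}.$$
By (7), the ratio tends to $U(x+X_L)(y+N'_L-L)/(U(x)y)$. The variable $\min_{[0,L]}X$ has no atom at $-x$. Scheffé's lemma now proves the claim for the positions. As for the blocks, either $q_b=q$ eventually, or $q=\infty$ and the probability of a split block in $(0,L]$ tends to zero.

(c) Points in cell $j$ have index $i>N_j'$, so their terms $2^{j-i}$ sum to at most $2^{j-N_j'}=2^{X_V-X_{V-j}}$. By (6),
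$$\mathbb E\bigl[2^{X_V-X_{V-j}}1_{\mathcal E_y}\bigr]=\sum_{k\ge0}2^{y-k}K_{V-j}(x_b,k)K_j(k,y)\ll(1+j)^{-3/2}(1+V-j)^{-3/2}.$$
By Mecke's formula, the expectation of $1_{\mathcal E_y}$ times the number of points in a cell is at most $K_V(x_b,y+1)\ll V^{-3/2}$. Divide both bounds by $\mathbb P(\mathcal E_y)$. ∎

### Definition of the measures

Under $\mathbb Q_x$ we have $N_t\le t+x$ for all $t$. By (3) and the Borel–Cantelli lemma, only finitely many blocks split. Adding an unsplit block to a set at most doubles its size. So the following quantities are eventually nonincreasing, and their limits exist $\mathbb Q$-almost everywhere:
$$\rho_h=\lim_{t\to\infty}\frac{|B_t\cup(B_t+h)|}{2^{N_t+1}}\quad(h<\infty),\qquad \rho_\infty=\lim_{t\to\infty}\frac{|B_t|}{2^{N_t}}.$$
They satisfy $\rho_\infty/2=\rho_0\le\rho_h\le\rho_\infty$.

Under $\mathbb Q'_y$ there are infinitely many points $s$. List their integer parts as $j_1\le j_2\le\cdots$. By Lemma 8(b), (c) and Fatou's lemma, this sequence is almost surely admissible.

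The density defining $\mathbb Q'_y$ depends only on the counts in unit intervals. So, given $(j_i)$, the multiset $\{2^{-s}\}$ has the law of $\{a_i\}$ in Section 4. Proposition 7(a) therefore defines $\phi(v)$ as a limit in measure under each $\mathbb Q_y'$, and hence $\mathbb Q'$-almost everywhere. Put
$$S'=\sum_s2^{-s},\qquad\Phi_u=\phi(1)+\phi(u-1),\qquad\sigma=\log_2\theta.$$
For measurable $\chi\ge0$ on $\mathbb R/\mathbb Z$, define
$$\int\chi\,d\mu_{q,h}=\int\rho_h^\sigma\,\chi(\log_2\rho_h)\,d\mathbb Q,\qquad\int\chi\,d\nu_u=\int w_u(S')\,\Phi_u^\sigma\,\chi(\log_2\Phi_u)\,d\mathbb Q'.\tag{13}$$
The integrands are taken to be zero where $\rho_h=0$ or $\Phi_u=0$, respectively.

**Lemma 9.** *Suppose also that $n-2b\to h$ and $n/b\to u$. Then*
$$\sqrt{2\pi}\,V^{3/2}\,\mathbb E\bigl[w_{n/b}(S/b)1_{\mathcal H}1_{\mathcal E_y}\bigr]\to J(x,y):=\iint w_u(S')\bigl(1-\exp(-e^\gamma2^{x-y}\rho_h\Phi_u)\bigr)\,d\mathbb Q_x\,d\mathbb Q'_y.$$

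*Proof.* Choose integers $L=L_b\to\infty$ so slowly that the total variation distance in Lemma 8(b) still tends to zero and $L\le\sqrt V$. If $h=\infty$, require also that $L2^L=o(n-2b)$. Let $t_b\in(L-1,L]$ be a cell endpoint, and put $B=B_{t_b}$.

Condition on the points and blocks in $(0,t_b]$, and on the counts in the cells above $t_b$. By Lemma 8(a), these data determine whether $\mathcal E_y$ holds. Suppose that it does. The $M=N_V-N_{t_b}$ remaining points are independent and uniform in their cells. Their block lengths are therefore the variables $d_i$ of Proposition 7.

Since $N_t\le t+x_b$, we have $\max B\ll L2^L=o(b)$, and so $S/b=\sum d_i/b+o(1)$. The same inequality and (3) show that the conditional probability of a split block in $(t_b,V]$ is $o(1)$. If there is none, then $\mathcal H$ is the event $R>0$ for
$$T=(b-B)\cup(n-b-B).$$
For large $b$, this is a set of positive integers.

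On one probability space, realise a pair of configurations with law $\mathbb Q_x\otimes\mathbb Q'_y/(U(x)y)$ and, for each $b$, a process with law $\mathbb P(\cdot\mid\mathcal E_y)$. We can do this so that the two ends of length $L$ agree with the limiting pair with probability tending to $1$. By Lemma 8(c), the sum
$$\sum_{i\le M:\ j_i^b\ge L}\bigl(2^{j_i^b-i}+2^{-j_i^b}\bigr)$$
has expectation $O(L^{-1/2})$. So every subsequence has a further subsequence along which, almost surely, the ends eventually agree and this sum tends to zero. Along it, $M\to\infty$, $j_i^b\to j_i$, and (9) holds.

Next, $2^{N_V}/b=2^{V+x_b-y}/b\to e^\gamma2^{x-y}$. If $h<\infty$, then $u=2$ and eventually $|T|=|B\cup(B+h)|$. If $h=\infty$, the two sets forming $T$ are eventually disjoint. In both cases,
$$\kappa_b\to e^\gamma2^{x-y}\rho_h\,\bigl([1]+[u-1]\bigr).$$
Thus Proposition 7(b) applies, with $\lambda=e^\gamma2^{x-y}\rho_h\Phi_u$.

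We have $w_{n/b}(s_b)\to w_u(s)$ whenever $s_b$ tends to a real number $s\notin\{u-1,u\}$, and $\sum a_i$ has no atoms. Hence the conditional expectation of $w_{n/b}(S/b)1_{\mathcal H}$ tends almost surely to $\mathbb E_a[w_u(\sum a_i)(1-e^{-\lambda})]$. Bounded convergence and the asymptotic for $\mathbb P(\mathcal E_y)$ finish the proof. ∎

## 6. Proof of Theorem 1

Consider a sequence with $b\to\infty$ and
$$(q_b,\ n-2b,\ n/b,\ \log_2b\bmod1)\to(q,h,u,t)\in\mathcal K\times\mathbb R/\mathbb Z.\tag{14}$$
Take $x>2$ with $x+t+\theta\gamma\equiv0\pmod 1$. Since $V\to t+\theta\gamma$ modulo $1$, we can choose $x_b\to x$ with $x_b+V\in\mathbb Z$.

For large $b$, the disjoint events $\mathcal E_y$ with $1\le y\le2x$ cover $\{\Delta<x-1\}$. Lemmas 6 and 9 give
$$\limsup_b\Bigl|\sqrt{2\pi}\,V^{3/2}\,\mathbb E\bigl[\theta^{X_V}w_{n/b}(S/b)1_{\mathcal H}\bigr]-\sum_{1\le y\le2x}\theta^{y-x}J(x,y)\Bigr|\ll(3/4)^x,$$
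with an absolute implied constant.

Substitute $z=y-x-\theta\gamma\in t+\mathbb Z$, so that $e^\gamma2^{x-y}=2^{-z}$. Let $x\to\infty$ in integer steps. The range of $z$ increases to $t+\mathbb Z$. For each fixed $z$, the measures $\mathbb Q_x$ and $\mathbb Q_y'$ increase to $\mathbb Q$ and $\mathbb Q'$. Also
$$\sum_{z\in t+\mathbb Z}\theta^z\bigl(1-e^{-2^{-z}\Lambda}\bigr)=\Lambda^\sigma g(t-\log_2\Lambda)\qquad(\Lambda>0).\tag{15}$$
By monotone convergence and (13), the sum over $y$ tends to $\theta^{\theta\gamma}(g*\mu_{q,h}*\nu_u)(t)$.

Now apply Lemma 4. We have $2^V\sim e^\gamma b$, $V\sim\theta\log b$, and $e^{(1-\delta)\gamma}\theta^{\theta\gamma}=e^{\theta\gamma}$. Hence, along every sequence satisfying (14),
$$b^\delta(\log b)^{3/2}\,p_{q_b}(n,b)\to f_{q,h,u}(t).\tag{16}$$

Every point of $\mathcal K\times\mathbb R/\mathbb Z$ arises in (14). Indeed, take $q_b=q$ and $b=\lfloor2^{k+t}\rfloor$ with $k\to\infty$. Then take $n=2b+h$ if $h<\infty$, take $n=b^2$ if $u=\infty$, and take $n=\lfloor ub+\sqrt b\rfloor$ otherwise.

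The limit in (16) is finite by Lemmas 4 and 6, with $A=0$. It is positive by (4) and the case $q=\infty$ of (1). Since $g$ lies between two positive constants, both measures in (13) are finite and nonzero.

To prove continuity, let $\xi_k\to\xi$ in $\mathcal K\times\mathbb R/\mathbb Z$, and fix a metric on the compact product space containing the quadruples in (14). By (16), we can choose $(q_k,n_k,b_k)$, with $b_k$ increasing, whose quadruple is within $1/k$ of $\xi_k$ and for which the left side of (16) is within $1/k$ of $f(\xi_k)$. This new sequence satisfies (14) with limit $\xi$. Applying (16) to it gives $f(\xi_k)\to f(\xi)$.

Finally, suppose the uniform asymptotic failed along a sequence with $b\to\infty$. By compactness, a subsequence satisfies (14). The pair $(h,u)$ prescribed in Theorem 1 has the same limit as $(n-2b,n/b)$. So (16) and continuity give a contradiction. ∎

## 7. Proofs of the corollaries

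*Proof of Corollary 3.* We have $\rho_0=\rho_\infty/2$. Halving does not change $\log_2\rho$ modulo $1$, and $2^{-\sigma}=\log2$. Hence $\mu_{q,0}=(\log2)\mu_{q,\infty}$, and
$$f_{q,0,2}=(\log2)\,f_{q,\infty,2}.\tag{17}$$
Apply Theorem 1 and the uniform continuity of $f$. ∎

*Proof of Corollary 2.* Everything except the strict inequality follows from Theorem 1 and the properties of $g$. By (17), it remains to show that $f_{q,\infty,2}>f_{\infty,\infty,2}$ for finite $q$.

Let $\bar B_t$ and $\bar\rho_h$ be obtained by replacing every block of length $d$ by $\{0,d\}$. These are the objects for $q=\infty$, and $\rho_\infty\ge\bar\rho_\infty$. The left side of (15) is strictly increasing in $\Lambda$. So it suffices to show that $\rho_\infty>\bar\rho_\infty$ on a set of positive $\mathbb Q$-measure.

Continuity of $\int_0^1f_{\infty,h,2}(t)\,dt$ at $h=\infty$ gives $\int\bar\rho_h^\sigma\,d\mathbb Q\to\int\bar\rho_\infty^\sigma\,d\mathbb Q$. Since $\bar\rho_h\le\bar\rho_\infty$, the ratio $\bar\rho_h/\bar\rho_\infty$ tends to $1$ in measure with respect to the finite nonzero measure $\bar\rho_\infty^\sigma\,d\mathbb Q$. Hence there are $k\ge1$ and $x>0$ such that
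$$\min(\bar\rho_k,\bar\rho_{2k})>0.9\,\bar\rho_\infty>0$$
on a set of positive $\mathbb Q_x$-measure. On that set, inclusion–exclusion gives
$$\liminf_{t\to\infty}2^{-N_t}\bigl|\bar B_t+\{0,k,2k\}\bigr|\ge(3-3\cdot0.2)\,\bar\rho_\infty=2.4\,\bar\rho_\infty.$$

Insert a point chosen uniformly from $\{s:d(s)=2k\}$, carrying the block $\{0,k,2k\}$. This block has positive probability because $q$ is finite. The new value of $\rho_\infty$ is at least $1.2$ times the old value of $\bar\rho_\infty$, while $\bar\rho_\infty$ does not increase. So the new configuration has $\rho_\infty>\bar\rho_\infty$.

At every time $t\ge\theta\ell_{2k}$, the $\mathbb Q_{x+1}$-density of the new configuration is at least the $\mathbb Q_x$-density of the old one. By Mecke's formula, the insertion therefore sends $\mathbb Q_x$ to a measure bounded by a constant multiple of $N_{\theta\ell_{2k}}\,d\mathbb Q_{x+1}$. Hence $\mathbb Q_{x+1}(\rho_\infty>\bar\rho_\infty)>0$. ∎
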